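\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}
\newcommand{\Cauchy}{\mathbf C}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Global smoothness of quasiconformal mappings on arbitrary sets, and Sakai's theorem for smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

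\begin{document}
\maketitle

\begin{abstract}
We characterize the compact planar sets on which principal quasiconformal mappings are smooth up to the boundary, with no a priori regularity or connectivity assumed. The main step extends Sakai's theorem on Schwarz functions to non-analytic data. It also describes the free boundary in the planar obstacle problem with smooth right-hand side: near every free boundary point, singular or not, the contact set is $\{y\le a(x)\}$ or $\{(y-a(x))^2\le h(x)\}$, with $a$ and $h$ smooth.
\end{abstract}

\section{Introduction}

A compactly supported function $\mu$ with $\|\mu\|_\infty<1$ determines a unique solution $f\in W^{1,2}_{loc}(\C)$ of the Beltrami equation
\[
\db f=\mu\,\partial f
\]
with $f(z)=z+O(1/z)$ at infinity. This \emph{principal solution} is a quasiconformal homeomorphism, and it is a smooth diffeomorphism on every open set where $\mu$ is smooth, see \cite[Chapters 5 and 15]{AIM}. Suppose that a smooth coefficient is cut off by the characteristic function of a set $E$. Then $f$ is smooth inside $E$ and conformal outside, and one asks for which sets the smoothness is \emph{global}, that is, holds up to the boundary of $E$.

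Sufficient conditions are known in some detail. Mateu, Orobitg and Verdera \cite{MOV} treated $C^{1+\eps}$-domains in the H\"older scale, and Sobolev versions followed in \cite{CMO,Prats,DGW}. Astala, Prats and Saksman \cite{APS} proved that $\mu\in F^s_{p,q}(\Omega)$ gives $f\in F^{s+1}_{p,q}(\Omega)$, for $0<s<1$ and $sp>2$, when $\partial\Omega$ has a bi-Lipschitz parameterization in $B^{s+1-1/p}_{p,p}$. They expect this condition to be sharp, in view of Tolsa's converse theorem \cite{Tolsa} for the Beurling transform on flat Lipschitz domains. All these works start from domains whose boundary is locally a graph.

Here we make no such assumption, and we find all the sets with global $C^\infty$-regularity. Null sets do not affect $f$, so we consider \emph{essential} compact sets: every disc centered on $E$ meets $E$ in positive area. As in \cite{APS}, function spaces on $E$ are spaces of restrictions, so $C^\infty(E)=C^\infty(\C)|_E$. Two kinds of boundary points will appear.

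\begin{definition}\label{def:thin}
Let $E$ be closed and $z_0\in\partial E$. We allow any rigid motion that takes $z_0$ to $0$, and write $z=x+iy$.

The point $z_0$ is \emph{regular} if $E=\{y\le a(x)\}$ near $0$, with $a\in C^\infty$.

The point $z_0$ is \emph{thin} if there are real functions $a,h\in C^\infty$, with $a(x)=O(x^2)$ and $h(x)=O(|x|^3)$, such that near $0$ the set $E$ is the closure of
\[
\{(y-a(x))^2<h(x)\},
\]
and the half-width $\rho=\sqrt{\max(h,0)}$ satisfies the following condition.
\begin{itemize}
\item[(H)] On $\supp\rho$, near $0$, the function $\displaystyle\mathcal H\rho(x)=\frac1\pi\,{\rm p.v.}\!\int_{-\delta}^{\delta}\frac{\rho(t)}{x-t}\,dt$ agrees with a $C^\infty$ function.
\end{itemize}
\end{definition}

Condition (H) does not depend on the small number $\delta>0$. It is the equation satisfied by the density of an equilibrium measure on the line in a smooth external field.

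\begin{theorem}\label{theo:principal}
For an essential compact set $E\subset\C$ the following are equivalent.
\begin{enumerate}[(a)]
\item For some $\mu\in C^\infty(\C)$ with $|\mu|<1$ on $E$ and $\mu\ne0$ on $\partial E$, the principal solution $f$ with coefficient $\mu\chi_E$ is bi-Lipschitz and $f|_E\in C^\infty(E)$.
\item The same conclusion holds for every $\mu\in C^\infty(\C)$ with $|\mu|<1$ on $E$.
\item Every point of $\partial E$ is regular or thin.
\item The Cauchy transform of $\chi_E$, restricted to $E$, lies in $C^\infty(E)$.
\end{enumerate}
\end{theorem}

These sets can be far from Lipschitz. For any $\rho\in C^\infty_c(\R)$ with $\rho\ge0$, the closure of $\{|y|<\rho(x)\}$ satisfies (c), and its thin points may form a Cantor set of positive length. For domains the answer is explicit.

\begin{corollary}\label{coro:domains}
Let $\Omega$ be a bounded domain which is the interior of its closure. Then $\overline\Omega$ satisfies the conditions of Theorem \ref{theo:principal} if and only if all but finitely many boundary points are regular, and near each remaining one, after a rigid motion, $\Omega$ is either
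\begin{enumerate}[(i)]
\item a cusp $\{x>0,\ |y-a(x)|<x^{3/2}b(x)\}$, with $b(x)>0$ for $x>0$, or
\item a double cusp $\{|y-a(x)|<\rho(x)\}$, with $\rho(0)=0$ and $\rho(x)>0$ for $x\neq0$.
\end{enumerate}
Here $a,b,\rho$ are $C^\infty$ near $0$, and $a(0)=a'(0)=0$.
\end{corollary}

\medskip
Let us turn to the free boundary problem behind these results. If $f$ agrees on $E$ with a smooth function $F$, then $f$ is a holomorphic function outside $E$ with boundary values $F$. For $F(z)=\bar z$ such a function is called a Schwarz function. Sakai's theorem \cite{Sakai91} says that a boundary with a Schwarz function is locally an analytic arc, a subset of one, two tangent analytic arcs, or an analytic cusp. It extends to real analytic data \cite{Sakai93}, and it is the basic regularity theorem for quadrature domains, Hele-Shaw flows and Coulomb gas droplets. For $C^\infty$ data this list is no longer complete: Schaeffer \cite{Schaeffer} constructed examples with infinitely many components and with Cantor sets of singular points. Our main result shows that a simple normal form nevertheless survives.

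\begin{theorem}\label{theo:sakai}
Let $3<m\le\infty$, $m\notin\N$, and $\beta=(m-1)/2$. Let $D$ be a disc and $F\in C^m(D)$ with $\db F\ne0$. Suppose that $S$ is continuous in $D$ and holomorphic outside the set $E=\{S=F\}$.

Let $z_0\in D\cap\partial E$ be a non-isolated point of $E$. Then, after a rigid motion taking $z_0$ to $0$, in a neighborhood of $0$ we have either
\[
E=\{y\le a(x)\}\qquad\text{or}\qquad E=\{(y-a(x))^2\le h(x)\}.
\]
Here $a,h\in C^\beta$ are real and vanish at $0$ together with their first derivatives. If $m=\infty$, then in the second case $h''(0)=0$ and {\rm(H)} holds.
\end{theorem}

The theorem applies directly to the classical obstacle problem.

\begin{corollary}\label{coro:obstacle}
Let $v\ge0$ be a $C^1$ solution of $\Delta v=\kappa\chi_{\{v>0\}}$ in a planar domain, where $\kappa>0$ is of class $C^\gamma$, $2<\gamma\le\infty$, $\gamma\notin\N$. Near every free boundary point, after a rigid motion, the contact set $\{v=0\}$ equals
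\[
\{y\le a(x)\}\qquad\text{or}\qquad\{(y-a(x))^2\le h(x)\},\qquad a,h\in C^{\gamma/2}.
\]
If $\gamma=\infty$, the whole singular set is locally contained in a $C^\infty$ curve. Moreover, at a singular point either $h$ vanishes to infinite order, or the contact set has an isolated point, a cusp ($h$ of odd order) or a tacnode ($h$ of order divisible by four).
\end{corollary}

Regular points of the obstacle problem are understood through the work of Caffarelli \cite{Caf77} and Kinderlehrer and Nirenberg \cite{KN}. Singular points in the plane were studied by Caffarelli and Rivi\`ere \cite{CR} and Monneau \cite{Monneau}. Figalli and Serra \cite{FS} showed that they lie locally on a $C^2$ curve, and Franceschini and Zato\'n \cite{FZ} that they lie on a $C^\infty$ curve up to a countable set. Asymptotics of the free boundary close to singular points were obtained in \cite{ESW}. Corollary \ref{coro:obstacle} removes the countable exceptional set. More importantly, it describes the contact set in a full neighborhood of each singular point. As far as we know, such a description was available only for analytic data.

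\medskip
We now sketch the proof of Theorem \ref{theo:sakai}. The graph of $S$ is a complex curve in $\C^2$ with boundary on the graph of $F$, which is a totally real surface. For analytic $F$ one can reflect the curve across this surface, as in \cite{Alexander}. For smooth $F$ the reflection is only approximate, with an error that is small close to the surface. This is the usual approach to the boundary regularity of analytic sets \cite{Chirka}. Our difficulty is that $E$ may have infinitely many components of all sizes, and that the error has to be small close to the \emph{projection} of $E$ on a line.

The key is Proposition \ref{prop:monotone}. It shows that an approximate complexification $X$ of the coordinate $x$ is a monotone map of the plane, with a quantitative bound. Hence $X$ collapses each vertical section of $E$ to a point, and maps the complement of $E$ injectively onto a slit domain. On this domain the sum and the squared difference of the inverse map and its reflection have no jump, and they produce $a$ and $h$.

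Several devices are borrowed. The barrier in Proposition \ref{prop:monotone} is of the kind used by Caffarelli \cite{Caf98}. Squaring a function to remove its jump is familiar from \cite{Lewy,DKM}. Reading smoothness from the decay of $\db$ is Dyn'kin's method \cite{Dynkin}. Studying a map through the injectivity of its linear perturbations is as in \cite{FaSz}. We do not use Sakai's theorem, and the argument reproves it, see Remark \ref{rem:analytic}.

Our characterization is complete only in the $C^\infty$ category. For finite smoothness we prove necessity, for $m>3$, and half of the derivatives are lost, see Remarks \ref{rem:half} and \ref{rem:sobolev}. We do not treat the question in \cite{APS} about the optimal range of Sobolev exponents on Besov domains.

\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes the notation and collects what we need on almost analytic functions. In Section \ref{sec:schwarz} we show that $S$ is Lipschitz and we find its blow-ups. Theorem \ref{theo:sakai} is proved in Section \ref{sec:sakai} and Theorem \ref{theo:principal} in Section \ref{sec:principal}. The two corollaries are deduced in Section \ref{sec:coro}.

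\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $B(z,r)$ for open discs, $D_r=B(0,r)$, and $dA$ for area. The Cauchy transform is
\[
\Cauchy g(z)=\frac1\pi\int\frac{g(w)}{z-w}\,dA(w),\qquad\text{so that}\qquad\db\,\Cauchy g=g .
\]
For non-integer $m$, $C^m$ is the H\"older class. When an exponent $m$ or $\beta$ is infinite, an estimate involving it is meant to hold for every finite value, with a constant depending on that value. We use freely that two Sobolev functions have the same differential almost everywhere on the set where they agree.

We need two consequences of the maximum principle.
\begin{itemize}
\item[(P1)] Let $\Lambda$ be superharmonic and bounded below in a bounded open set. If $\liminf\Lambda\ge0$ at all boundary points but one, then $\Lambda\ge0$.
\item[(P2)] Let $\Lambda\ge0$ be continuous on $\overline{B(z_1,r)}$, with $\Delta\Lambda\ge3$ on $\{\Lambda>0\}$. If $z_1\in\overline{\{\Lambda>0\}}$, then $\max\Lambda\ge\frac34r^2$.
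\end{itemize}
The second follows by comparison with $\frac34|z-z_1|^2$. Also, wherever a complex $C^2$ function $U$ does not vanish,
\begin{equation}\label{eq:kato}
\Delta|U|^2\ge4|\db U|^2-2|U||\Delta U|,\qquad \Delta|U|\ge-|\Delta U| .
\end{equation}

For $\rho$ H\"older continuous on $[-\delta,\delta]$ we put
\[
\mathcal K\rho(\xi)=\frac1{\pi i}\int_{-\delta}^{\delta}\frac{\rho(t)}{t-\xi}\,dt .
\]
By the Plemelj--Privalov theorem, $\mathcal K\rho$ is continuous up to $(-\delta,\delta)$ from each side, and
\begin{equation}\label{eq:plemelj}
\mathcal K\rho(x\pm i0)=\pm\rho(x)+i\,\mathcal H\rho(x).
\end{equation}

\subsection{Almost analytic functions}
Identify the plane with $\{w=\bar z\}\subset\C^2$. A function $F\in C^m$ near $0$ has an \emph{almost analytic extension} $\widetilde F\in C^m$ near $0\in\C^2$. This means that $\widetilde F(z,\bar z)=F(z)$ and
\begin{equation}\label{eq:almost}
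|D^k\widetilde F_{\bar z}|+|D^k\widetilde F_{\bar w}|\le C|w-\bar z|^{m-1-k},\qquad 0\le k\le m-1 .
\end{equation}
One obtains it by applying Whitney's extension theorem \cite{Whitney}, \cite[Chapter VI]{Stein} to the complexified Taylor polynomials of $F$; compare \cite{HW}. In the same way a function $a\in C^\infty(\R)$ has a smooth extension $\tilde a$ to $\C$ with $|\db\tilde a(\xi)|\le C_N|\im\xi|^N$ for all $N$.

A function $g$ defined off the real axis has \emph{no jump} if its vertical limits $g(x+i0)$ and $g(x-i0)$ exist and agree for almost every $x$. The next lemma is essentially due to Dyn'kin \cite{Dynkin}.

\begin{lemma}\label{lem:dynkin}
Let $B=D_r$, let $K\subset B\cap\R$ be relatively closed with $0\in K$, and let $1<\beta\le\infty$, $\beta\notin\N$. Suppose that $g\in C^1(B\setminus\R)$ is bounded, has no jump, and satisfies
\[
|\db g(\xi)|\le C\dist(\xi,K)^{\beta-1}.
\]
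Then $g$ extends continuously to $B$, and the following hold near $0$.
\begin{enumerate}[(i)]
\item For $x\in K$ there is a holomorphic polynomial $T_x$ of degree less than $\beta$ with $|g(\xi)-T_x(\xi)|\le C|\xi-x|^\beta$.
\item There is $g_0\in C^\beta(\R)$ with $|g-g_0|\le C\dist(\cdot,K)^\beta$ on the real axis.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrate by parts over $\{|\im\xi|>t\}$ and let $t\to0$. The boundary terms cancel by dominated convergence, so the pointwise $\db g$ is also the distributional one. Hence $g$ is the sum of $\Cauchy(\chi_B\db g)$ and a holomorphic function, and it is continuous.

Let $\beta$ be finite, $n=\lfloor\beta\rfloor$ and $x\in K$. Insert
\[
\frac1{\eta-\xi}=\sum_{j=0}^n\frac{(\xi-x)^j}{(\eta-x)^{j+1}}+\frac{(\xi-x)^{n+1}}{(\eta-x)^{n+1}(\eta-\xi)}
\]
in the Cauchy transform. Since $|\db g(\eta)|\le C|\eta-x|^{\beta-1}$, all the integrals converge, and the remainder is at most
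\[
C|\xi-x|^{n+1}\int_\C\frac{|\eta-x|^{\beta-n-2}}{|\eta-\xi|}\,dA(\eta)=C'|\xi-x|^\beta .
\]
This proves (i). It follows that $T_x-T_{x'}=O(|x-x'|^\beta)$ on $B(x,|x-x'|)$. By Cauchy's estimates the jets $T_x$ satisfy Whitney's compatibility conditions, and his theorem gives (ii). If $\beta=\infty$, the polynomials $T_x$ for the finite exponents are truncations of one formal series, and we use the $C^\infty$ version of Whitney's theorem.
\end{proof}

\section{Schwarz functions}\label{sec:schwarz}

In this section and the next, $F$, $S$ and $E$ are as in Theorem \ref{theo:sakai}, and $\Sigma=D\setminus E$.

\begin{lemma}\label{lem:lipschitz}
The function $S$ is locally Lipschitz. More precisely, suppose that $\overline{D_2}\subset D$, and that on $\overline{D_2}$ we have $|\partial F|+|\db F|\le L$ and $|S-S_0|\le\eta$ for some $L$-Lipschitz function $S_0$. Then $S$ is $(L+2\eta)$-Lipschitz on $\overline{D_1}$.
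\end{lemma}

\begin{proof}
Let $g$ be one of the functions $\pm\re(S-F)$, $\pm\im(S-F)$. Then $|\Delta g|\le|\Delta F|$ in $\Sigma$. For $t>0$ and real $\psi\in C_c^\infty(D)$, the function $\psi^2(g-t)^+$ has compact support in $\Sigma$. Testing with it gives
\[
\int\psi^2|\nabla(g-t)^+|^2\le4\int|\nabla\psi|^2g^2+2\int\psi^2|g||\Delta F| .
\]
Letting $t\to0$ we find that $S\in W^{1,2}_{loc}(D)$. In particular $DS=DF$ almost everywhere on $E$.

Let $|\lambda|>L+2\eta$ and $G(z)=S(z)-\lambda z$. We have $\db G=0$ in $\Sigma$, and $|\db G|\le\frac L{|\lambda|}|\partial G|$ almost everywhere on $E\cap D_2$. So $G$ is quasiregular in $D_2$. If $|z'|\le1$ and $|z|=2$, then
\[
|S(z)-S(z')|\le L|z-z'|+2\eta<|\lambda||z-z'| .
\]
Thus $G-G(z')$ has winding number one along $\partial D_2$. By Stoilow's factorization \cite[Section 5.5]{AIM}, quasiregular maps obey the argument principle, so $z'$ is the only zero of $G-G(z')$ in $D_2$. In other words, no difference quotient of $S$ on $\overline{D_1}$ equals $\lambda$. This proves the second claim. The first follows by rescaling and taking $S_0=0$.
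\end{proof}

Let now $z_0=0$ be a non-isolated point of $E$ lying on $\partial E$. Subtracting an affine holomorphic function from $S$ and $F$ and dividing by $\db F(0)$ does not change $E$. So we may assume that
\begin{equation}\label{eq:normal}
F(z)=\bar z+O(|z|^2).
\end{equation}
A rotation replaces $S(z)$ by $e^{i\theta}S(e^{i\theta}z)$, and similarly for $F$, which preserves \eqref{eq:normal}.

\begin{lemma}\label{lem:blowup}
After a rotation, there are $r_j\to0$ such that $S(r_jz)/r_j$ converges locally uniformly to
\[
S_0(z)=z\qquad\text{or}\qquad S_0(z)=x+i|y| .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lipschitz}, near $0$ the function $\sigma(z)=S(z)/z$ is bounded and $|D\sigma|\le C/|z|$. By Stokes' theorem the integrals of its Jacobian $J_\sigma$ over the annuli $\{r<|z|<r_0\}$ are bounded independently of $r$. In $\Sigma$ we have $J_\sigma=|\sigma'|^2$. Almost everywhere on $E$ we have $J_\sigma=J_{F/z}=O(1/|z|)$, by \eqref{eq:normal} and because the Jacobian of $\bar z/z$ vanishes. Hence
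\begin{equation}\label{eq:energy}
\int_{\Sigma\cap D_{r_0}}|\sigma'|^2\,dA<\infty .
\end{equation}

Choose $z_j\in E\setminus\{0\}$ tending to $0$ and put $r_j=|z_j|$. Along a subsequence, $S(r_jz)/r_j$ converges locally uniformly to a function $S_0$. The open set $\Sigma_0=\{S_0\ne\bar z\}$ omits $0$ and a point of the unit circle. It is not empty: by \eqref{eq:kato} we have $\Delta|S-F|^2\ge3$ in $\Sigma$ near $0$, so (P2) applies at $0$.

A compact subset of $\Sigma_0$ lies in $\Sigma/r_j$ for large $j$. So $S_0$ is holomorphic in $\Sigma_0$, and $(S_0/z)'=0$ there by \eqref{eq:energy}. Let $O$ be a component of $\Sigma_0$, with $S_0=\lambda z$ in $O$. Then $\lambda z\ne\bar z$ in $O$ and $\lambda z=\bar z$ on $\partial O$, so $O$ is a component of $\{\lambda z\ne\bar z\}$. It is not $\C\setminus\{0\}$. Therefore $|\lambda|=1$ and $O$ is a half-plane bounded by the line $\{\lambda z=\bar z\}$. After a rotation, $\lambda=1$ and $O=\{y>0\}$. The only other possible component is $\{y<0\}$, again with $\lambda=1$.
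\end{proof}

\section{Proof of Theorem \ref{theo:sakai}}\label{sec:sakai}

We keep the normalization of Lemma \ref{lem:blowup}.

\subsection{Straightening the boundary condition}\label{sec:W}
Let $\widetilde F$ be an almost analytic extension of $F$. By \eqref{eq:normal}, its differential at the origin is $(z,w)\mapsto w$. So near the origin the equation $\widetilde F(z,w)=s$ has a unique solution $w=\Theta(z,s)$, with $\Theta\in C^m$. We define
\[
W(z)=\Theta(z,S(z)),\qquad u(z)=W(z)-\bar z .
\]
Then $W$ is Lipschitz near $0$. Since $\Theta(z,F(z))=\bar z$, the modulus $|u|$ is comparable to $|S-F|$. In particular $E=\{u=0\}$ and $|u|\le C\dist(\cdot,E)$.

Put $\phi=\db W$ in $\Sigma$ and $\phi=0$ on $E$. We claim that in $\Sigma$, near $0$,
\begin{equation}\label{eq:Wbounds}
|D^kW|\le C|u|^{1-k}\quad(1\le k\le m),\qquad |D^k\phi|\le C|u|^{m-1-k}\quad(0\le k\le m-1).
\end{equation}
Indeed, Cauchy's estimates give $|S^{(k)}|\le C\dist(\cdot,E)^{1-k}\le C|u|^{1-k}$, and the first bound follows from the chain rule. Applying $\db$ to $\widetilde F(z,W)=S$ we get
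\[
\phi=-\bigl(\widetilde F_{\bar z}+\widetilde F_{\bar w}\,\overline{\partial W}\bigr)\big/\widetilde F_w ,
\]
where the derivatives of $\widetilde F$ are taken at $(z,W(z))$. The second bound now follows from \eqref{eq:almost} and the first one. As $m>3$, the function $\phi$ is $C^2$ in a full neighborhood of $0$, and it vanishes on $E$ with its derivatives up to order two.

The main character of the proof is
\[
X(z)=\tfrac12\bigl(z+W(z)\bigr)=x+\tfrac12u(z).
\]
It equals $x$ on $E$, and $\db X=\phi/2$ in $\Sigma$. For $z\ne z'$ we set
\[
M(z,z')=\re\frac{X(z)-X(z')}{z-z'} .
\]

\begin{lemma}\label{lem:scale}
Let $\eps>0$. Replace $W(z)$ by $W(r_jz)/r_j$, and rescale $E,u,\phi,X$ accordingly. If $j$ is large enough, then on $\overline{D_1}$ the function $W$ is $(1+\eps)$-Lipschitz, and
\begin{equation}\label{eq:scale}
|W-S_0|\le\eps,\qquad\|\phi\|_{C^2}\le\eps,\qquad M(z,z')\ge\tfrac14|u(z)|-\eps .
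\end{equation}
\end{lemma}

\begin{proof}
Denote the rescaled objects by an index $j$, and those built from $W=S_0$ by the index $0$. We have $F_j\to\bar z$ and $\Theta_j(z,s)\to s$ in $C^1_{loc}$, and $S_0$ is $1$-Lipschitz. So $W_j\to S_0$ locally uniformly, and by Lemma \ref{lem:lipschitz} the Lipschitz constant of $W_j$ on $\overline{D_1}$ is at most $1+o(1)$. In particular $M_j\ge-o(1)$. Also, $\phi_j(z)=\phi(r_jz)$ tends to $0$ in $C^2$.

For the last inequality, note first that $M_0(z,z')\ge\frac14|u_0(z)|$ on $\overline{D_1}$. If $S_0=z$, this holds because $M_0=1$ and $|u_0|\le2$. If $S_0=x+i|y|$, then $X_0=x+iy^+$ and $|u_0|=2y^+$, and $M_0$ is a convex combination of $1$ and
\[
\frac{y^+-(y')^+}{y-y'}\ge\frac{y^+}2 .
\]
Now let $z_j\ne z_j'$ in $\overline{D_1}$ converge to $z$ and $z'$. If $z\ne z'$, then $M_j(z_j,z_j')\to M_0(z,z')$. If $z=z'$ and $u_0(z)\ne0$, then $X_j$ converges to the identity in $C^1$ near $z$, so $M_j(z_j,z_j')\to1$. If $z=z'$ and $u_0(z)=0$, then $u_j(z_j)\to0$. In all three cases
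\[
\liminf\bigl(M_j(z_j,z_j')-\tfrac14|u_j(z_j)|\bigr)\ge0 ,
\]
and the claim follows by compactness.
\end{proof}

From now on $\eps$ is a small absolute constant, and we work at a fixed scale given by Lemma \ref{lem:scale}.

\subsection{Monotonicity}

\begin{proposition}\label{prop:monotone}
For all distinct $z,z'\in D_{1/2}$,
\[
M(z,z')\ge\tfrac1{32}\bigl(|u(z)|+|u(z')|\bigr).
\]
\end{proposition}

\begin{proof}
Put $c=1/32$ and $P=|u|+|u|^2$. In $\Sigma\cap D_1$ we have $\db u=\phi-1$, $\Delta u=4\partial\phi$ and $|u|\le3$. So by \eqref{eq:kato},
\begin{equation}\label{eq:P}
\Delta|u|^2\ge3\quad\text{and}\quad\Delta P\ge3\qquad\text{in }\Sigma\cap D_1 .
\end{equation}
Since $P\le4|u|$ and $M$ is symmetric, \eqref{eq:scale} gives
\begin{equation}\label{eq:almostpos}
M(z,z')\ge cP(z)+cP(z')-\eps\qquad\text{on }\overline{D_1}.
\end{equation}
We will remove the $\eps$ in two steps. If both points lie in $E$ there is nothing to do, since then
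\begin{equation}\label{eq:onE}
M(z,z')=\frac{(x-x')^2}{|z-z'|^2}\ge0 .
\end{equation}

\emph{Step 1.} Let $z'\in E\cap D_{3/4}$ and $z_1\in\Sigma\cap D_{3/4}$. In $\Sigma\cap B(z_1,\frac14)$ consider the bounded function
\[
\Lambda(z)=M(z,z')-cP(z)+\tfrac c2|z-z_1|^2 .
\]
As $\phi$ and $D\phi$ vanish at $z'$, Taylor's formula gives
\[
|\Delta_zM(z,z')|\le2\left|\frac{\partial\phi(z)}{z-z'}-\frac{\phi(z)}{(z-z')^2}\right|\le C\eps .
\]
Hence $\Delta\Lambda\le C\eps-3c+2c<0$. At the boundary points in $E\setminus\{z'\}$ we have $\Lambda\ge0$ by \eqref{eq:onE}. On the circle $|z-z_1|=\frac14$ we have $\Lambda\ge c/32-\eps>0$ by \eqref{eq:almostpos}. So (P1) gives $\Lambda(z_1)\ge0$. Together with \eqref{eq:onE}, this proves that
\begin{equation}\label{eq:goal}
M(z,z')\ge cP(z)+cP(z')
\end{equation}
whenever $z,z'\in D_{3/4}$ and at least one of them lies in $E$.

\emph{Step 2.} Let $z_1$ and $z_1+\tau$ be distinct points of $\Sigma\cap D_{1/2}$. On the open set of those $z\in B(z_1,\frac14)$ for which $z$ and $z+\tau$ both lie in $\Sigma$, consider
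\[
\Lambda(z)=M(z,z+\tau)-cP(z)-cP(z+\tau)+\tfrac c2|z-z_1|^2 .
\]
The Laplacian of the first term is $2\re\bigl((\partial\phi(z+\tau)-\partial\phi(z))/\tau\bigr)$, which is at most $C\eps$. So $\Lambda$ is again superharmonic. It is nonnegative on the circle by \eqref{eq:almostpos}, and on the rest of the boundary by Step 1. Thus $\Lambda(z_1)\ge0$, and \eqref{eq:goal} holds for all pairs in $D_{1/2}$.
\end{proof}

\subsection{The slit domain}
Let $B=D_{1/4}$ and
\[
E_x=\{y:\ x+iy\in E\cap D_{1/2}\},\qquad K=\{x\in B\cap\R:\ E_x\ne\emptyset\}.
\]
Note that $0\in K$. Proposition \ref{prop:monotone} has the following consequences in $D_{1/2}$.
\begin{enumerate}[(1)]
\item If $X(z)=X(z')$ and $z\ne z'$, then both points lie in $E$.
\item Each $E_x$ is an interval. Indeed, let $y_1<y<y_2$ with $y_1,y_2\in E_x$, and $z=x+iy$. The two numbers $M(z,x+iy_k)=\im X(z)/(y-y_k)$ cannot both be positive, so $u(z)=0$.
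\item Let $z\in\Sigma$ and $X(z)=x+it$ with $x\in K$, $t\neq0$. Then $t(\im z-y)>0$ for all $y\in E_x$, because $M(z,x+iy)>0$.
\item In $\Sigma$ both singular values of $DX$ are at least $|u|/16$. So $X$ is a local diffeomorphism there, with $|J_X|\ge|u|^2/256$.
\item If $z\in\Sigma$ and $x\in K$, then $|u(z)|^2\le C|X(z)-x|$. Indeed, for $z'\in E$ with real part $x$ we have $|X(z)-x|\ge|u(z)||z-z'|/32$ and $|u(z)|\le3|z-z'|$.
\end{enumerate}
Let $Z$ be the inverse of the injective map $X|_{\Sigma\cap D_{1/2}}$, and put
\[
Y(\xi)=-i\bigl(Z(\xi)-\xi\bigr),\qquad Y^*(\xi)=\overline{Y(\bar\xi)} .
\]
Since $\db Z=-(\db X/J_X)\circ Z$, we obtain from \eqref{eq:Wbounds}, (4) and (5) that
\begin{equation}\label{eq:dbarY}
|\db Y(\xi)|\le C|u(Z(\xi))|^{m-3}\le C\dist(\xi,K)^{\beta-1}.
\end{equation}
The same bound holds for $Y^*$. We now distinguish the two blow-ups.

\medskip\noindent\emph{Case $S_0=z$.} Here $|X-z|\le\eps$. So $E\cap D_{1/2}\subset\{|y|\le\eps\}$, the set $K$ is relatively closed, and $E_x=[y_-(x),y_+(x)]$ for $x\in K$. By the degree, every $\xi\in B$ has a preimage in $D_{1/2}$. Thus $Y$ is a $C^1$ function on $B\setminus K$, and $|Y|\le\eps$.

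Let $x\in K$. As $t\to0$, every limit point of $Z(x+it)$ is mapped to $x$, so by (1) it lies in $\{x\}\times E_x$. With (3) we conclude that
\[
Y(x\pm i0)=y_\pm(x),\qquad Y^*(x\pm i0)=y_\mp(x).
\]
Define $A=\frac12(Y+Y^*)$ and $R=\frac12(Y-Y^*)$. On $K$,
\begin{equation}\label{eq:AR}
A(x\pm i0)=\tfrac12(y_++y_-),\qquad R(x\pm i0)=\pm\tfrac12(y_+-y_-).
\end{equation}
At real points outside $K$ both functions are continuous, with $A=\re Y$ and $R^2=-(\im Y)^2\le0$.

So $A$ and $R^2$ have no jump, and they are real on the real axis. By \eqref{eq:dbarY} and Lemma \ref{lem:dynkin} there are real $a,h_0\in C^\beta$ such that
\[
|a-A|+|h_0-R^2|\le C\dist(\cdot,K)^\beta
\]
on the real axis near $0$. Let $\{\psi_I\}$ be a Whitney partition of unity for the complement of $K$, and near $0$ set
\[
\omega=\sum_I\Bigl(e^{-1/|I|}+\sup_{\supp\psi_I}|h_0-R^2|\Bigr)\psi_I,\qquad h=h_0-\omega .
\]
Then $|\omega^{(k)}|\le C_k\dist(\cdot,K)^{\beta-k}$ outside $K$, so $\omega\in C^\beta$. On $K$ we have $h=R^2$, and outside $K$ we have $h<R^2\le0$. In view of \eqref{eq:AR},
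\[
E=\{(y-a(x))^2\le h(x)\}\qquad\text{near }0 .
\]

The estimate $|X-z|\le\eps$ holds at all later scales of Lemma \ref{lem:blowup}, with $\eps\to0$. By the degree and (1), there are therefore radii $t_i\to0$ with $\sup_{D_{t_i}}|Y|=o(t_i)$. Hence $a(0)=h(0)=0$, and
\[
a(t_i/2)=o(t_i)+O(t_i^\beta),\qquad h(t_i/2)=o(t_i^2)+O(t_i^\beta).
\]
This gives $a'(0)=h'(0)=0$, and also $h''(0)=0$ if $m=\infty$.

Finally, let $m=\infty$. The function $\rho=\sqrt{\max(h,0)}$ is H\"older continuous. It equals $\frac12(y_+-y_-)$ on $K$ and vanishes outside $K$. By \eqref{eq:plemelj} and \eqref{eq:AR}, $R-\mathcal K\rho$ has no jump near $0$ and equals $-i\mathcal H\rho$ on $K$. Lemma \ref{lem:dynkin} now gives (H).

\medskip\noindent\emph{Case $S_0=x+i|y|$.} Here $|u-2iy^+|\le\eps$, so $E\cap D_1\subset\{y\le\eps\}$. Moreover $\Sigma\cap D_{3/4}\subset\{y\ge-2\eps\}$. Otherwise there would be a disc of radius $2\eps$, centered in $\Sigma$, on which $|u|\le\eps$, contrary to \eqref{eq:P} and (P2). Thus $K=B\cap\R$, and by (2) there are numbers $y_+(x)$ with $|y_+(x)|\le2\eps$ such that $E=\{y\le y_+(x)\}$ in $D_{1/2}\cap\{|x|<\frac14\}$.

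On the part of $\partial D_{1/2}$ where $y<-2\eps$, the map $X$ is real. On the rest, $|X-z|\le3\eps$. So the curve $X(\partial D_{1/2})$ misses the half-disc $B^+=B\cap\{\im\xi>0\}$. It winds once around $i/8$, by comparison with $x+iy^+$, and hence once around every point of $B^+$. Therefore $Y$ is defined on $B^+$, with $|Y|\le3\eps$. As before, $Y(x+i0)=y_+(x)$.

The function equal to $Y$ in the upper half of $B$ and to $Y^*$ in the lower half has no jump. By \eqref{eq:dbarY} and Lemma \ref{lem:dynkin}, $a=y_+$ is of class $C^\beta$ near $0$. The later scales give $a(0)=a'(0)=0$ as above. This completes the proof of Theorem \ref{theo:sakai}. \qed

\begin{remark}\label{rem:analytic}
If $F$ is real analytic we can take $\widetilde F$ holomorphic. Then $\phi=0$, and $A$ and $R^2$ are holomorphic. At a real point outside $K$ we have $\im u(Z)=0$, so $\im Y=\frac12\re u(Z)\ne0$ and $R^2<0$. Thus $a=A$ and $h=R^2$ are analytic, and we recover Sakai's description of the boundary.
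\end{remark}

\begin{remark}\label{rem:half}
The exponent $(m-1)/2$ comes from the tips of the components of $E$, where the tangent is vertical. For the $C^m$ curve $x=y^2+y|y|^{m-1}$, the midpoint of the vertical chord at $x>0$ is asymptotic to $-\frac12x^{(m-1)/2}$.
\end{remark}

\section{Proof of Theorem \ref{theo:principal}}\label{sec:principal}

Clearly (b) implies (a). We prove (a)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(b).

\subsection{Necessity of the geometric condition}

\begin{lemma}\label{lem:essential}
Let $E$ be an essential compact set and $F\in C^\infty(\C)$, with $\db F\ne0$ on $\partial E$. Let $S\in W^{1,2}_{loc}$ be continuous, holomorphic outside $E$ and equal to $F$ on $E$. Put $E'=\{S=F\}$ and let $z_0\in\partial E$. Then $E'\setminus E$ has zero area near $z_0$, and $z_0$ is a non-isolated boundary point of $E'$. Moreover, $z_0$ is a regular or thin point of $E$.
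\end{lemma}

\begin{proof}
Near $z_0$ we have $\db S=\db F\ne0$ almost everywhere on $E'$, while $\db S=0$ outside $E$. So $E'\setminus E$ is null there. Since $E$ is closed, $z_0$ is not interior to $E'$, and since $E$ is essential, it is not isolated. Theorem \ref{theo:sakai} applies to $E'$. Near $z_0$ the set $E$ is the support of $\chi_{E'}\,dA$, which is $\{y\le a(x)\}$ in the first case and the closure of $\{(y-a(x))^2<h(x)\}$ in the second.
\end{proof}

Assume (a), and let $F\in C^\infty(\C)$ agree with $f$ on $E$. Almost everywhere on $E$ we have $\db F=\mu\,\partial F$ and $|\partial F|\ge c>0$, because $f$ is bi-Lipschitz. As $E$ is essential, both relations hold everywhere on $E$. So $\db F\ne0$ on $\partial E$, and Lemma \ref{lem:essential} with $S=f$ gives (c).

\subsection{The Cauchy transform}\label{sec:cauchy}
Assume (c). By a partition of unity, it is enough to show that near each point of $E$ the function $\Cauchy\chi_E$ agrees on $E$ with a smooth function. In the interior, $\Cauchy\chi_E-\bar z$ is holomorphic. At a regular point the claim is classical, since there $\Cauchy\chi_E-\bar z$ is, up to a holomorphic function, the Cauchy integral of a smooth density on a smooth arc.

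So let $0$ be a thin point, $K=\supp\rho$ and $y_\pm=a\pm\rho$. Then $0$ is a non-isolated point of $K$. By (H) there is a smooth real function $V$ with $V=\mathcal H\rho$ on $K$ near $0$. Define
\begin{equation}\label{eq:R}
R=\mathcal K\rho-i\widetilde V .
\end{equation}
Near $0$ this function is smooth outside $K$, and $R(x\pm i0)=\pm\rho(x)$ on $K$ by \eqref{eq:plemelj}. Also $|\db R|\le C_N|\im\xi|^N$ for all $N$. Thus $R^2$ has no jump, and by Lemma \ref{lem:dynkin} it has a holomorphic Taylor expansion at $0$. On $K$ it equals $h(x)=O(|x|^3)$. Therefore $R(\xi)=O(|\xi|^{3/2})$. We put
\[
Y=\tilde a+R,\qquad Z(\xi)=\xi+iY(\xi),
\]
so that $Y(\xi)=O(|\xi|^{3/2})$ and $Y(t\pm i0)=y_\pm(t)$ for $t\in K$.

Fix a small $r>0$. Let $z=x+iy$, with $|x|<r/2$ and $y_-(x)<y<y_+(x)$, and consider
\[
q(\xi)=\frac{Z(\xi)-z}{\xi-x}=1+i\,\frac{Y(\xi)-y}{\xi-x}.
\]
We claim that
\begin{equation}\label{eq:q}
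\re q\ge\tfrac12\qquad\text{in }D_r\setminus K .
\end{equation}
We have $|\db q|\le C$ there, with $C$ independent of $z$. So $e=\Cauchy(\chi_{D_r\setminus K}\db q)$ satisfies $|e|\le Cr$, and $q-e$ is holomorphic in $D_r\setminus K$. On $\partial D_r$ we have $|q-1|\le Cr^{1/2}$. At the points of $K\setminus\{x\}$, $\re q$ tends to $1$. Near $x$ the function $\rho$ is positive and smooth, so $Y$ is smooth up to the real axis from each side. Hence, for $\pm\im\xi>0$,
\[
\re q(\xi)=(y_\pm(x)-y)\,\frac{\im\xi}{|\xi-x|^2}+O(1),
\]
which is bounded below. Now (P1) gives $\re(q-e)\ge1-Cr^{1/2}$, and \eqref{eq:q} follows.

Let $\ell=\log q$ be the principal branch. It has at most a logarithmic singularity at $x$, and for $t\in K\setminus\{x\}$,
\[
\ell(t+i0)-\ell(t-i0)=\int_{y_-(t)}^{y_+(t)}\frac{i\,ds}{t+is-z}.
\]
Take $\psi\in C_c^\infty(D_r)$ equal to $1$ on $D_{r/2}$. Stokes' theorem for $\psi\ell$ in the two half-planes gives
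\begin{equation}\label{eq:stokes}
\frac12\int_K\psi(t)\int_{y_-(t)}^{y_+(t)}\frac{ds\,dt}{t+is-z}
=\int\ell\,\db\psi\,dA+\int\psi\,\frac{\db Z}{Z-z}\,dA .
\end{equation}
The left side differs from $-\frac\pi2\Cauchy\chi_E(z)$ by a function holomorphic near $0$.

On the support of $\db\psi$ we have $|q-1|<\frac12$ for all $z\in\C$ close to $0$. So the first integral on the right is a smooth function of $z$ near $0$. In the second integral, $|Z(\xi)-z|\ge\frac12|\im\xi|$ by \eqref{eq:q}. Its value therefore does not change if we insert the factor $\theta(|Z-z|/|\im\xi|)$, where $\theta$ is smooth, vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. After this, the derivatives of order $k$ in $z$ of the integrand are bounded by $C|\db Z||\im\xi|^{-1-k}$, which is bounded. So the modified integral is smooth in all of $\C$.

Thus $\Cauchy\chi_E$ agrees with a smooth function on $\{(y-a(x))^2<h(x)\}$ near $0$, and by continuity on the closure of this set. This proves (d).

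\subsection{Principal mappings}
Assume (d), and let $\mu$ and $f$ be as in (b). Put $S=\Cauchy\chi_E$ and let $F$ be a smooth function equal to $S$ on $E$. Then $\db F=1$ on $E$, so Lemma \ref{lem:essential} applies. Fix a point of $\partial E$ and move it to $0$. Let $W$ and $u$ be the functions of Section \ref{sec:W} for the set $E'=\{S=F\}$, and let $\Sigma$ be the complement of $E'$. By Lemma \ref{lem:scale}, for any $\eps>0$ the function $W$ is $(1+\eps)$-Lipschitz near $0$.

Let $\Phi$ be a smooth local solution of $\db\Phi=\mu\,\partial\Phi$ with $\Phi(z)=z+\mu(0)\bar z+O(|z|^2)$. Define
\[
G(z)=\widetilde\Phi(z,W(z)).
\]
Near $0$, the Lipschitz constant of $G(z)-z$ is at most $|\mu(0)|(1+\eps)+\eps<1$. So $G$ is bi-Lipschitz and preserves orientation. On $E'$ we have $G=\Phi$, so $G$ and $f$ have the same Beltrami coefficient almost everywhere on $E'$.

In $\Sigma$ the map $f$ is conformal, while
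\[
\db G=\widetilde\Phi_{\bar z}+\widetilde\Phi_w\,\phi+\widetilde\Phi_{\bar w}\,\overline{\partial W}.
\]
By \eqref{eq:almost} and \eqref{eq:Wbounds}, every derivative of $\db G$ is $O(|u|^N)$ for all $N$. Every derivative of $G$, and of $G^{-1}$ at the corresponding point, is bounded by a negative power of $|u|$.

The Beltrami coefficient of $\Psi=f\circ G^{-1}$ vanishes almost everywhere on $G(E')$, and on $G(\Sigma)$ it equals $-(\db G/\overline{\partial G})\circ G^{-1}$. By the preceding bounds, all its derivatives are $O(\dist(\cdot,G(E'))^N)$ for all $N$. So this coefficient is $C^\infty$ in a full neighborhood of $0$, and $\Psi$ is a smooth diffeomorphism there. Consequently $f=\Psi\circ G$ is bi-Lipschitz near $0$, and on $E$ it agrees with the smooth function $\Psi\circ\Phi$.

Away from $\partial E$ the map $f$ is a smooth diffeomorphism, and $f'\to1$ at infinity. Compactness and a partition of unity now give (b). \qed

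\begin{remark}
The bi-Lipschitz assumption in (a) serves only to ensure that $DF\ne0$. This is automatic if $|\mu|<1/3$ on $E$, because then $f^{-1}$ is H\"older continuous with an exponent larger than $1/2$. In general, corners can occur at a critical point of $F$. Let $L(x+iy)=\lambda x+iy$ with $\lambda=\tan\frac{5\pi}{12}/\tan\frac{\pi}{12}$, and let $E=\{|x|\ge|y|\tan\frac\pi{12}\}$. For a suitable $c>0$, the map equal to $L^3$ on $E$ and to $-cz^3$ outside $E$ is continuous, and it sends the four sectors onto four right-angled sectors. It is a quasiconformal map with coefficient $\frac{\lambda-1}{\lambda+1}\chi_E$, and it is a polynomial on $E$.
\end{remark}

\section{Domains and the obstacle problem}\label{sec:coro}

We first make condition (H) explicit in the two simplest situations.

\begin{lemma}\label{lem:H}
Let $h\in C^\infty$, $h(x)=O(|x|^3)$ and $\rho=\sqrt{\max(h,0)}$.
\begin{enumerate}[(i)]
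\item If $\supp\rho$ is a neighborhood of $0$, then {\rm(H)} holds if and only if $\rho$ is smooth near $0$.
\item If $\supp\rho=[0,\infty)$ near $0$, then {\rm(H)} holds if and only if $\rho(x)=x^{3/2}b(x)$ for small $x\ge0$, with $b$ smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi^{3/2}$ be the branch with $0<\arg\xi<2\pi$, so that $(x\pm i0)^{3/2}=\pm x^{3/2}$ for $x>0$. Assume (H) and take $R$ from \eqref{eq:R}; recall that $R=O(|\xi|^{3/2})$. In case (i) apply Lemma \ref{lem:dynkin} to $\operatorname{sign}(\im\xi)R$, and in case (ii) to $R/\xi^{3/2}$. These functions are bounded and have no jump, so their restrictions to the real axis are smooth. This gives the stated form of $\rho$.

Conversely, if $\rho$ is smooth, so is $\mathcal H\rho$. In case (ii), the function $\xi^{3/2}\tilde b-\mathcal K\rho$ has no jump and equals $-i\mathcal H\rho$ for $x>0$, so Lemma \ref{lem:dynkin} gives (H).
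\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:domains}]
Cusps and double cusps are thin points by Lemma \ref{lem:H}, with $h=x^3b^2$ and $h=\rho^2$ respectively.

Conversely, let $0$ be a thin point of $\overline\Omega$. Then $\Omega=\{(y-a(x))^2<h(x)\}$ in a box $Q=(-\delta,\delta)\times(-\eta,\eta)$, where we can arrange that $|a|+\rho<\eta$ and $\Omega\not\subset Q$. A component of $\{h>0\}$ compactly contained in $(-\delta,\delta)$ would give a component of $\Omega$ inside $Q$. This is impossible, so $\{h>0\}$ has at most two components in $(-\delta,\delta)$. After decreasing $\delta$, and rotating by $\pi$ if needed, $\{h>0\}$ is $(0,\delta)$ or $(-\delta,\delta)\setminus\{0\}$. Lemma \ref{lem:H} shows that $0$ is a cusp or a double cusp. All other boundary points near $0$ are regular. So the thin points form a closed discrete subset of $\partial\Omega$, which is finite.
\end{proof}

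\begin{remark}\label{rem:sobolev}
The same argument gives a statement in the Sobolev scale of \cite{APS}. Let $\Omega$ be as in Corollary \ref{coro:domains}, and let $\mu$ be supported in $\overline\Omega$, with $|\mu|\ge c>0$ in $\Omega$. Suppose that the principal solution is bi-Lipschitz and lies in $W^{s+1,p}(\Omega)$, with $s-2/p>2$. By the Sobolev embedding it agrees on $\overline\Omega$ with a function $F\in C^m$, $m>3$, and $\db F\ne0$ on $\overline\Omega$. Theorem \ref{theo:sakai} and the connectivity argument above show that $\partial\Omega$ is a $C^1$ curve near all but finitely many of its points.
\end{remark}

\begin{proof}[Proof of Corollary \ref{coro:obstacle}]
Let $0$ be a free boundary point. If it is isolated in $\{v=0\}$, we take $a=0$ and $h=-x^2$. Otherwise, solve $\Delta v_0=\kappa$ near $0$, and put
\[
F=\partial v_0\in C^{\gamma+1},\qquad S=\partial(v_0-v).
\]
Then $\db F=\kappa/4\ne0$, and $E=\{S=F\}=\{\nabla v=0\}$ contains the contact set. Outside $E$ we have $v>0$, so $S$ is holomorphic there. The origin is not interior to $E$, since $v$ does not vanish identically near it. Thus Theorem \ref{theo:sakai} applies, with $\beta=\gamma/2$.

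If $E=\{y\le a(x)\}$, then $v$ is constant on $E$, and $E$ is the contact set. Suppose that $E=\{(y-a(x))^2\le h(x)\}$, and let $K_0=\{x:\ v(x,a(x))=0\}$. The function $v$ is constant on each vertical section of $E$, so the contact set consists of the sections over $K_0$. If $h(x)>0$, then $(x,a(x))$ is interior to $E$. There $\Delta v=0$, so $v=0$ and $x\in K_0$. Hence $h\le0$ outside $K_0$. Take $\omega\ge0$ smooth with zero set $K_0$. Then
\[
\{v=0\}=\{(y-a(x))^2\le h(x)-\omega(x)\},
\]
which proves the first claim.

Now let $\gamma=\infty$. A boundary point of this set is regular unless $h-\omega$ and its derivative both vanish at $x$. So the singular points lie on the smooth curve $y=a(x)$.

Since $0$ is a non-isolated point of $K_0$, the function $\omega$ vanishes to infinite order at $0$. Suppose that $h$ has finite order $n\geq3$ at $0$. Near $0$, the set $\{h\ge0\}$ is then an interval, and it is not a single point. So $E$ is connected near $0$ and equals the contact set. If $n$ is odd we have a cusp. If $n$ is even, then $h>0$ on both sides of $0$, and $\sqrt h$ is smooth by Lemma \ref{lem:H}. This forces $n/2$ to be even.
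\end{proof}

\end{document}
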